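\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\A{\mathbb A}\def\B{\mathbb B}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\Z{\mathbb Z}\def\LL{\mathbb L}\def\OF{\mathcal O_F}
\def\cE{\mathcal E}\def\cN{\mathcal N}\def\cT{\mathcal T}\def\cW{\mathcal W}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\HH{\mathsf H}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\dv}{div}

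\title[On the decay of $p$-adic oscillatory integrals]{On the decay of $p$-adic oscillatory integrals -- the case of an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L07, 11S40, 14E18 (primary), 14B05, 14G45 (secondary).}

\begin{document}
\begin{abstract}
Let $f$ be a polynomial of degree $d\geq2$ in $n$ variables, and let $s$ be the dimension of the critical locus of its leading form. We show that over every $p$-adic field, with no assumption on the reduction of $f$, oscillatory integrals with phase $f$ decay with the optimal exponent $(n-s)/d$. We also obtain uniformity in $p$, which proves the Cluckers--Nguyen form of Igusa's conjecture for all moduli. For homogeneous $f$, we show that a decay rate valid at almost all primes is valid at all primes, up to an arbitrarily small loss. The main geometric step is a transfer principle: a range of homological stability for the complex jet schemes of a hypersurface passes to its Greenberg schemes at every prime.
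\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Glazer and Hendel \cite{GH19,GH21} proved that high convolution powers of a strongly dominant morphism, from a smooth variety to a connected algebraic group, are flat with reduced fibers of rational singularities. Their proofs estimate the regularity of pushforwards of smooth $p$-adic measures. These estimates have unspecified exponents, and they are established for large $p$. When the target is the additive group, the regularity in question is governed by the following integrals.

\begin{defn}
Let $F$ be a finite extension of $\Q_p$, let $\psi$ be an additive character of conductor $\OF$, and let $\Phi$ be a Schwartz--Bruhat function on $F^n$. For $f\in F[x_1,\dots,x_n]$ and $\lambda\in F$, set
\[
E_{f,\Phi}(\lambda)=\int_{F^n}\Phi(x)\psi(\lambda f(x))\,dx .
\]
If $f$ has coefficients in $\Z$ and $a$ is prime to $N$, set
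\[
S_f(a/N)=N^{-n}\sum_{x\in(\Z/N\Z)^n}\exp\bigl(2\pi i\,af(x)/N\bigr).
\]
\end{defn}

Thus $E_{f,\Phi}$ is the Fourier transform of $f_*(\Phi\,dx)$, and its rate of decay is the regularity gained with each convolution.

\begin{question}\label{q}~
\begin{enumerate}
\item What is the optimal rate of decay for polynomials of a given degree?
\item Can the finitely many primes of bad reduction have a worse rate than the others?
\end{enumerate}
\end{question}

From now on $f$ has degree $d\ge2$, and $s$ is the dimension of the critical locus in $\A^n$ of its homogeneous part of degree $d$. Building on Igusa's conjectures \cite{Igu78}, Cluckers and Nguyen predicted that the answer to (1) is $(n-s)/d$ \cite[Conjecture 1]{CN}. The example $x_1^d+\dots+x_{n-s}^d$ shows that no larger exponent is possible.

Birch \cite{Bir62} obtained the exponent $(n-s)/(2^{d-1}(d-1))$ for forms, and Nguyen \cite{Ngu} obtained $(n-s)/(2(d-1))$ in general. The conjecture is known when $(n-s)/d\le1$, when $n\le4$, and for Newton non-degenerate polynomials; see \cite{CMN19,CN}. Weighted homogeneous isolated singularities are treated at large primes in \cite{NY}. The survey \cite[\S1.1]{Clu} records that the problem is open even for one fixed prime and $s=0$.

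\subsection{Main results}

\subsubsection{Analytic results}

\begin{thmx}\label{A}~
\begin{enumerate}
\item Let $p$ be any prime, let $F/\Q_p$ be finite, and let $f\in F[x_1,\dots,x_n]$. For every $\Phi$ there is $C>0$ such that
\[
|E_{f,\Phi}(\lambda)|\le C\,|\lambda|^{-(n-s)/d}(\log|\lambda|)^{n-1}\qquad(|\lambda|>1).
\]
\item Let $f\in\Z[x_1,\dots,x_n]$ and $\epsilon>0$. There is $C>0$ such that, for all $N\geq1$ and all $a$ prime to $N$,
\[
|S_f(a/N)|\le C\,N^{-(n-s)/d+\epsilon}.
\]
\end{enumerate}
\end{thmx}

Part (2) is \cite[Conjecture 1]{CN}. Part (1) has the following consequences.

\begin{cor}\label{cor}
Let $F$, $f$ and $\Phi$ be as in Theorem \ref{A}(1).
\begin{enumerate}
\item If $k(n-s)>d$, then the $k$-th convolution power of $f_*(\Phi\,dx)$ has a density which is H\"older of every exponent less than $k(n-s)/d-1$.
\item Let $\chi$ be a character of $\OF^\times$. Every pole of the zeta function $\int\Phi\,\chi(\mathrm{ac}\,f)|f|^z dx$ with $\re z>-(n-s)/d$ has real part $-1$. In particular, the strong monodromy conjecture holds in this range at every prime.
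\end{enumerate}
\end{cor}

For homogeneous polynomials, the answer to Question \ref{q}(2) is negative, whatever the true rate is.

\begin{thmx}\label{B}
Let $f\in\Z[x_1,\dots,x_n]$ be homogeneous, and let $\sigma>0$. Suppose that for all but finitely many $p$ there is $C_p$ such that $|S_f(a/p^m)|\le C_p\,p^{-\sigma m}$ for all $m$ and all $a$ prime to $p$. Then both parts of Theorem \ref{A} hold for $f$ with $\sigma$ in place of $(n-s)/d$.
\end{thmx}

Igusa proved the hypothesis for every $\sigma$ below an exponent attached to a log resolution. Theorem \ref{B} therefore contains his original conjecture, as recalled in the introduction of \cite{CN}.

\subsubsection{Algebro-geometric results}

Let $Z_m$ be the space of arcs on which $f$ vanishes to order at least $m$. It is cut out in $Z_{m-1}$ by one equation, so a Gysin map compares the two spaces. We write $c_f(m)$ for the first codegree in which this comparison fails, with coefficients in $\mathbb F_\ell$ (Definition \ref{def:c}). If $f$ has coefficients in $\OF$, the same construction with Witt vectors in place of power series gives a number $c_{f,F}(m)$.

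\begin{thmx}\label{C}
Let $F/\Q_p$ be finite, let $f\in\OF[x_1,\dots,x_n]$, let $\ell\ne p$, and let $\sigma>0$. If $c_f(m)\ge2\sigma m-O(1)$, then $c_{f,F}(m)\ge2\sigma m-O(1)$.
\end{thmx}

The hypothesis concerns only characteristic zero. Nothing is assumed about $f$ modulo $p$.

\begin{thmx}\label{D}
Let $f\in\C[x_1,\dots,x_n]$ and let $\ell\equiv1\bmod d$. Then $c_f(m)\ge2m(n-s)/d$ for all $m\ge1$.
\end{thmx}

\subsection{Further discussion of the main results}

A resolution of singularities usually has divisors that would contribute a slower decay than Theorem \ref{A} allows. One must show that their contributions cancel, and at a bad prime there is no explicit formula for them. The proof has four parts.
\begin{enumerate}
\item We let two points collide. This makes the cohomology of jet spaces at one point act on the cohomology of jet spaces at the other. In mixed characteristic, a point of characteristic zero, with local ring $B_{\mathrm{dR}}^+$, can collide with the point of characteristic $p$.
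\item Each divisor of the resolution gives cycle classes in characteristic zero. If one of them lies in the image of the Gysin map, the divisor does not affect the stability range, in either characteristic. This gives Theorem \ref{C}.
\item Smith theory for a twisted action of $\mu_\ell$ gives a recursive inequality for $c_f(m)$. Together with (2), it gives Theorem \ref{D}.
\item The trace formula, applied to high convolution powers of $f(x)-f(y)$, gives Theorems \ref{A} and \ref{B}.
\end{enumerate}

The stratification by contact orders is that of Denef and Loeser \cite{DL98}, used cohomologically in \cite{BFLN}. Colliding points is the factorization idea of Beilinson and Drinfeld \cite{BD04}, and its mixed characteristic form comes from Fargues and Scholze \cite[Chapter VI]{FS}. Our comparison of $B_{\mathrm{dR}}^+$ with power series is modelled on Bando's comparison of affine Grassmannians \cite{Ban}. Part (2) resembles Evens' finite generation argument \cite{Eve61}. Combining Steenrod's power construction with localization on loop spaces appears in \cite{Sei15,Lon21}.

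\subsection{Future questions and directions}

The minimal exponent of $f$ is at least $(n-s)/d$ (see \cite[\S2]{CN}), and it is expected to be the exact local decay rate. We do not prove this. By Theorem \ref{C}, the corresponding decay estimate at all primes would follow from a stability range for complex jet schemes. We also do not prove the refinement \cite[Conjecture 1.6]{Clu} of Theorem \ref{A}(2), which replaces $p^{m\epsilon}$ by $m^n$ with a constant independent of $p$.

\subsection{Structure of the paper}

Section \ref{s:pre} fixes notation and recalls the tools. Section \ref{s:fam} constructs the families of jet spaces. Theorem \ref{C} is proved in Section \ref{s:tr}, Theorem \ref{D} in Section \ref{s:smith}, and the analytic results in Section \ref{s:an}.

\subsection{Conventions}
\begin{itemize}
\item $F$ has uniformizer $\pi$ and residue field $\mathbb F_q$. The completed maximal unramified extension of $\OF$ is $\breve{\mathcal O}_F$.
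\item Coefficients are $\Lambda=\mathbb F_\ell$ unless stated otherwise. Tate twists are trivialized until Section \ref{s:an}.
\item Greenberg schemes are taken perfect, which does not affect \'etale cohomology.
\item The constant $C$ may change from line to line.
\end{itemize}

\section{Preliminaries}\label{s:pre}

We treat two cases in parallel.
\begin{itemize}
\item \emph{Geometric case:} $K$ is algebraically closed of characteristic zero, $O=K[t]$, $V=K[[t]]$, $\pi=t$ and $f\in K[x]$.
\item \emph{Arithmetic case:} $O=V=\breve{\mathcal O}_F$, $K=\mathrm{Frac}\,O$, $f\in\OF[x]$ and $\ell\neq p$.
\end{itemize}

\subsection{Jet spaces and Gysin maps}

We view $(V/\pi^L)^n$ as an affine space of dimension $nL$ over the residue field. A \emph{cylinder} $W\subset V^n$ is the preimage of a locally closed subset $W_L$ of this space. Put
\[
\HH^i(W)=H_c^{2nL-i}(W_L,\Lambda)^\vee .
\]
This does not depend on $L$. A closed subcylinder $W'\subset W$ gives a long exact sequence
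\[
\cdots\to\HH^i(W')\to\HH^i(W)\to\HH^i(W\setminus W')\to\HH^{i+1}(W')\to\cdots .
\]
If $W'$ is the zero locus of a function, the boundary of its Kummer class lies in $H^2_{W'}(W,\Lambda)$. It defines a Gysin map $\HH^{i-2}(W)\to\HH^i(W')$.

Let $Z_m=\{\ord f\ge m\}$. The function $f/\pi^{m-1}\bmod\pi$ on $Z_{m-1}$ and the inclusion $Z_m\subset Z_{m-1}$ give maps
\[
e:\HH^{i-2}(Z_{m-1})\to\HH^i(Z_m),\qquad \iota:\HH^i(Z_m)\to\HH^i(Z_{m-1}).
\]
The class defining $e$ vanishes once its support is forgotten. Hence
\begin{equation}\label{eq:ei}
e\iota=0,\qquad\iota e=0.
\end{equation}

\begin{defn}\label{def:c}
For $m\ge1$, let $c(m)\in\Z_{\geq0}\cup\{\infty\}$ be the lowest degree in which the cone of $e$ has cohomology. Equivalently, it is the least $i$ such that $e$ is not onto $\HH^i(Z_m)$, or is not injective on $\HH^{i-1}(Z_{m-1})$. We write $c_f(m)$ in the geometric case and $c_{f,F}(m)$ in the arithmetic case.
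\end{defn}

Over any field of characteristic zero, $c_f$ is computed over an algebraic closure. It is unchanged by field extensions, affine changes of variables and scaling of $f$. The definition also applies to polynomials with coefficients in $K[t]$.

\begin{lem}\label{lem:deep}
Let $g\in V[x]$ be non-constant, and fix $i$. For $a$ large, $\HH^j(W)=0$ for all $j\le i$ and all cylinders $W\subset\{\ord g\ge a\}$.
\end{lem}

\begin{proof}
After a linear change of variables, $g=\gamma x_1^D+(\text{lower terms in }x_1)$ with $0\ne\gamma\in V$. Fix $x_2,\dots,x_n$ and the first $j$ digits of $x_1$. Write $g(x_1+\pi^jw)=\pi^hG(w)$ with $G\not\equiv0\bmod\pi$, so that $h\le jD+\ord\gamma$. If $h<a$, the next digit must be a root of $G\bmod\pi$. So each fiber of the projection of $W_L$ to $(x_2,\dots,x_n)$ lies in finitely many affine spaces of codimension at least $(a-\ord\gamma)/D$. The claim follows by cohomological dimension.
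\end{proof}

\subsection{Resolutions, charts and types}

Fix a log resolution $Y\to\A^n_K$ of $f$, obtained by blowing up an ideal cosupported in $\{f=0\}$. Let $E_j$, $j\in I$, be the irreducible components of $\dv f$ on $Y$. Let $N_j$ and $\nu_j-1$ be their multiplicities in $\dv f$ and in the Jacobian.

Choose an ideal $\fa\subset O[x]$, cosupported in $\{\pi f=0\}$, whose blow-up $\cY$ is a model of $Y$ on which each $E_j$ extends to an effective Cartier divisor $\cE_j$. In the geometric case we take the constant model. Let $A$ be the divisor of $\fa$ on $\cY$. We call $A$, $\dv f$ and the $\cE_j$ the \emph{marked divisors}. After multiplying $\fa$ by $f$, and in the arithmetic case by a power of $\pi$, every marked divisor is at most $A$.

A \emph{chart over $K$} is an affine open $\cN\subset Y$ with an \'etale map to $\A^n$, such that each $E_j$ meeting $\cN$ is cut out by a coordinate $g_j$. In the geometric case, a \emph{chart} is the base change to $O$ of a chart over $K$, and we set $\fb=(1)$. In the arithmetic case, a \emph{chart} is an affine open $\cN$ in the blow-up of $\cY$ along an ideal $\fb$ containing a power of $\pi$. We require that it have irreducible special fiber, and carry an \'etale map to $\A^n_O$ making $\cN_K$ a chart over $K$. On a chart, the marked divisors and the Jacobian are given by monomials in $\pi$ and the $g_j$.

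\begin{lem}\label{lem:neron}
There are finitely many charts such that every arc of $\cY$ lifts to one of them.
\end{lem}

\begin{proof}
Only the arithmetic case needs an argument. The arcs lifting to a given chart form a constructible set. By compactness of the constructible topology, it suffices to find a chart for each arc $y$ with values in $W_{\OF}(\Bbbk)$, where $\Bbbk\supset\overline{\mathbb F}_q$ is a perfect field.

Let $J$ be the set of $j$ such that $y$ is generically contained in $E_j$. We repeatedly blow up ideals containing a power of $\pi$, and shrink to an affine neighborhood $U$ of $y$. Let $g_j$ be a local equation of $\cE_j$. For $j\notin J$, blowing up $(g_j,\pi^{\ord g_j(y)})$ lets us remove $E_j$ from $U$. By N\'eron smoothening \cite[\S\S3.1, 3.6]{BLR90}, we may then assume that the closure $\cE$ of $\bigcap_{j\in J}E_j$ in $U$ is smooth.

Choose $c$ with $\pi^cI_\cE\subset(g_j)_{j\in J}$, and let $U'$ be the affine blow-up obtained by adjoining $g_j'=g_j/\pi^c$ for $j\in J$. On $U'$ we have $I_\cE\subset(g_j')_{j\in J}$, so the $g_j'$ cut out a copy of $\cE$, which contains $y$. Thus $|J|$ equations cut out a smooth subscheme of dimension $n-|J|$ in the $n$-dimensional special fiber of the flat scheme $U'$. It follows that $U'$ is smooth along $\cE$, and that the $g_j'$ extend to \'etale coordinates near $y$.
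\end{proof}

Fix such charts. An arc with $\ord\fa<\infty$ lifts uniquely to $\cY$. Let $\tau=(\tau_A,\tau_f,(\tau_j)_{j\in I})$ record its contact orders with the marked divisors, and let $T_\tau$ be the cylinder of arcs with these orders. For a marked divisor $D$, the orders of $D$ and of $A-D$ are both upper semicontinuous. So $T_\tau$ is open and closed in $\{\ord\fa=\tau_A\}$.

Let $v_j$ be the vector of multiplicities of the marked divisors along $E_j$. The vectors that occur on a chart $\cN$ have the form
\begin{equation}\label{eq:type}
\tau=\tau_\cN+\sum_{E_j\cap\cN\ne\emptyset}a_jv_j,\qquad a_j\ge0,
\end{equation}
where $\tau_\cN$ depends only on $\cN$. We call any vector of this form a \emph{type}. As $\tau$ runs over the types, $\tau-\sum_j\tau_jv_j$ takes finitely many values.

In $\overline K[[t]]^n$, consider the arcs whose lift has contact order $k\geq1$ with $E_j$ and meets no other component. They form a cylinder of pure codimension $k\nu_j$. Its closure has a fundamental class, whose image in $\HH^{2k\nu_j}(Z_{kN_j})$ we denote by $y_{j,k}$.

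\begin{defn}
The index $j$ is \emph{negligible} if $y_{j,k}$ lies in the image of $e$ for some $k$.
\end{defn}

In both cases this is a condition on jet schemes in characteristic zero.

\subsection{Cohomology of diamonds}\label{ss:dia}

We use the compactly supported cohomology of diamonds \cite{Sch}. It satisfies base change, excision, the K\"unneth formula and v-descent. On algebraic varieties it agrees with the usual theory (\cite[\S5.7]{Hub96}, \cite[\S27]{Sch}).

An \emph{affine tower} is a composition of torsors under vector bundles over structure sheaves of untilts. If $h$ is an affine tower of total rank $\kappa$, then $Rh_!$ has cohomological dimension $2\kappa$, and the trace $Rh_!\Lambda\to\Lambda[-2\kappa]$ is an isomorphism. Separated \'etale maps also have traces. Traces are compatible with composition, products and base change.

Let $S$ be a perfectoid disc over an algebraically closed field, and let $\cW\to S$ be a family with algebraic fiber $\cW_0$. The point $0$ is the limit of the discs around it. So $H_c^*(\cW_0)$ is the colimit of the cohomology of these discs with coefficients in $R\Gamma_c(\cW/S)$ (see \cite[\S14]{Sch}). Extending classes to a disc and restricting them gives a \emph{specialization map}
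\[
\spe:H^*_c(\cW_0)\to H^*_c(\cW_\eta)
\]
for classical points $\eta\ne0$ close to $0$. Given finitely many morphisms between such complexes on $S$, the maps $\spe$ commute with all of them once $\eta$ is close enough to $0$. For a constant complex, $\spe$ is the identity.

\section{Families of jet spaces}\label{s:fam}

\subsection{Three families of rings}

Let $\mathbf C$ be an algebraically closed perfectoid field of characteristic $p$, with pseudo-uniformizer $\varpi$. Let $S$ be the perfectoid disc $\{|z|\le|\varpi|\}$ over $\mathbf C$, and let $\mathrm{Spa}(R,R^+)$ run over affinoid perfectoid spaces over $S$. We define a sheaf of $O$-algebras $\B$.

\begin{enumerate}
\item[(I)] In the geometric case we may take $K=\C_p$ for an auxiliary prime $p\ne\ell$, and $\mathbf C=K^\flat$. Put $\xi=t-z^\sharp$, and let $\B$ be the $\pi\xi$-adic completion of $R^\sharp[t]$.
\item[(II)] In the arithmetic case put $\xi=\pi-[z]$, and let $\B$ be the $\pi\xi$-adic completion of $W_{\OF}(R^+)[1/[\varpi]]$. This is the ring attached to a divisor of degree two in \cite[\S VI.1]{FS}.
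\end{enumerate}

In both cases $\pi$ and $\xi$ are non-zero-divisors, and $\B/\pi$ and $\B/\xi$ are structure sheaves of untilts. Put $\delta=\pi\xi$. Then $\cX_L=(\B/\delta^L)^n$ is an affine tower over $S$.

At $z=0$ we have $\xi=\pi$, and the fiber of $\cX_L$ is the diamond of the jet space $(V/\pi^{2L})^n$. At a classical point $\eta\ne0$, the element $\pi-\xi$ is a unit, and the fiber is
\[
(V/\pi^L)^n\times(B_\eta/\xi^L)^n.
\]
Here $B_\eta=R^\sharp[[\xi]]$ in case (I), and $B_\eta=B^+_{\mathrm{dR}}(R^\sharp)$ in case (II). In both cases $B_\eta$ is a $K$-algebra. We mark subsets of the second factor with a superscript $\eta$, and define $\HH^i$ and $e$ for them by the same formulas as before.

A third family connects $B_{\mathrm{dR}}^+$ with power series.

\begin{enumerate}
\item[(III)] Fix $\eta$ in case (II), and write $\xi_\eta=\pi-[\eta]$. Let $S$ now be the perfectoid unit disc, with coordinate $z$, and let
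\[
\B=\varprojlim_L\;B_\eta[t]/(t^L,\ \xi_\eta-[z]t),\qquad\xi=t.
\]
\end{enumerate}

Here $\pi\in K$ is a unit and $\B/\xi=R^\sharp$. Since $\xi_\eta$ is a non-zero-divisor in $B_\eta$, so is $\xi$ in $\B$. The fiber at $z=0$ is $R^\sharp[[t]]$, and the fiber at $z=1$ is $B_\eta$.

\subsection{Change of variables}

Let $\cN$ be a chart, taken over $K$ in case (III). Let $a=(a_j)$ and $b=(b_j)$ be vectors of non-negative integers, indexed by the $E_j$ meeting $\cN$. Let $\cN_{a,b}$ be the base change of the \'etale map $\cN\to\A^n$ along
\[
g_j=\pi^{a_j}\xi^{b_j}u_j,\qquad u_j\in\mathbb G_m,
\]
with the other coordinates unchanged. It is smooth over $\B$ and has \'etale coordinates. Let $\mathsf J$ be the Jacobian matrix of its map to the original affine space. Then $\det\mathsf J$ is a unit times a monomial in $\pi$ and $\xi$. Let $\kappa$ be the degree of this monomial, ignoring $\pi$ in case (III). We get a map
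\[
h:\cN_{a,b}(\B/\delta^L)\to\cX_L.
\]

\begin{lem}\label{lem:cov}
Let $L$ be large, and let $\cT\subset\cX_L$ be a locally closed subdiamond over which $h$ is surjective as a map of v-sheaves. There is a canonical isomorphism $Rh_!\Lambda|_\cT\simeq\Lambda[-2\kappa]$. It is compatible with base change, and with the product decomposition at $\eta$.
\end{lem}

\begin{proof}
The chart is open in the blow-up of $\A^n$ along an ideal whose pullback to $\cN_{a,b}$ is generated by a monomial in $\pi$ and $\xi$. A point $y\in\cN_{a,b}(\B)$ is recovered from $h(y)$ by dividing the generators of this ideal, and then the $g_j$, by such monomials. Hence there is $c$, independent of $L$, such that $h(y)\equiv h(y')\bmod\delta^L$ implies $y\equiv y'\bmod\delta^{L-c}$. Enlarge $c$ so that $\det\mathsf J$ divides $\delta^c$, and let $L\ge2c$. By Taylor's formula, $h$ is a torsor over $\cT$ under
\[
\ker\bigl(\mathsf J\mid(\delta^{L-c}\B/\delta^L\B)^n\bigr)\simeq\B^n/\mathsf J\B^n .
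\]

Let $\delta_1\in\{\pi,\xi\}$ be a non-unit factor of $\det\mathsf J$. The space of lines in the kernel of $\mathsf J\bmod\delta_1$ is proper and surjective over the base, so it is a v-cover. Locally on this cover, a change of basis makes the first column of $\mathsf J$ divisible by $\delta_1$. By induction, $\B^n/\mathsf J\B^n$ has v-locally a filtration with $\kappa$ quotients, each isomorphic to $\B/\pi$ or $\B/\xi$. So $h$ is v-locally an affine tower, and its trace trivializes $Rh_!\Lambda[2\kappa]$.

To descend this trivialization, we check at geometric points that it does not depend on the filtration. There the filtration is a composition series of a module of finite length. Any two composition series are connected by changes of one term at a time. Such a change takes place in a semisimple subquotient of length two, which is a plane over one residue field or a product of two lines. Both orders give the same trace. The compatibilities follow from those of traces.
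\end{proof}

\subsection{Cycle classes over $B_\eta$}

Fix $j$ and $k$, and put $M=kN_j$ and $b_0=k\ord_{E_j}\fa$. Let $\cN$ be a chart over $K$ meeting $E_j$, and let $b$ have entry $k$ at $j$ and $0$ elsewhere. Then $\cN_{0,b}(B_\eta/\xi^L)$ is an affine tower over a smooth variety. It maps onto the open part of $T^\eta_{kv_j}$ consisting of arcs centered in $\cN$. Its trace and Lemma \ref{lem:cov} therefore define a \emph{fundamental class} on this open part.

\begin{lem}\label{lem:class}
Fix finitely many charts over $K$. In cases (I) and (II), for $L$ large, there is a class
\[
y\in\HH^{2k\nu_j}\bigl(Z_M^\eta\cap\{\ord\fa\ge b_0\}\bigr)
\]
with the following properties.
\begin{enumerate}
\item Its restriction to $\{\ord\fa=b_0\}$ is supported on $T^\eta_{kv_j}$, and equals the fundamental class on each of the given charts.
\item If $y_{j,k}$ lies in the image of $e$, then so does the image of $y$ in $\HH^{2k\nu_j}(Z^\eta_M)$.
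\end{enumerate}
\end{lem}

\begin{proof}
In case (I) we take the algebraic cycle class. In case (II) we transport it along family (III). Let $\cW\subset\cX_L$ be defined by conditions on $\ord f$, on $\ord\fa$, on the type, or on the center of the lifted arc. We claim that for fixed $i$ and large $L$, the cohomology sheaf of $R\Gamma_c(\cW/S)$ in degree $2nL-i$ is a local system.

The proof of Lemma \ref{lem:deep} applies to each geometric fiber, with affine towers in place of affine spaces. So we may remove $\{\ord\fa\ge a\}$ for some large $a$. Stratify the rest by the type, and by the first chart in a finite cover of $Y$ that contains the center. For each stratum $\cT$, the space $h^{-1}(\cT)$ is an affine tower over the product of $S$ with a fixed variety. By Lemma \ref{lem:cov}, $R\Gamma_c(\cT/S)$ is constant. The claim follows by excision.

The restriction maps, the pushforward maps, the map $e$ and the traces on charts are morphisms of these local systems. Since $S$ is connected, parallel transport from $z=0$ to $z=1$ carries the algebraic class to a class satisfying (1) and (2).
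\end{proof}

\section{The transfer principle}\label{s:tr}

In this section we work in case (I) or (II), and prove the following.

\begin{thm}\label{thm:fg}
Let $\sigma>0$, and suppose that every $j$ with $\nu_j<\sigma N_j$ is negligible. Then there is $C$ such that
\[
c(m)\ge2\sigma m-C\quad\text{and}\quad\dim\HH^*(Z_m)\le Cm^C\qquad(m\ge1).
\]
\end{thm}

\subsection{Collision operators}

Each comparison below involves finitely many groups. For each one we take $L$ large and $\eta$ close to $0$. In the end we keep only inequalities between dimensions, so these choices need not be coherent.

The closed family $\cZ_{m,M}=\{f\in\pi^m\xi^M\B\}\subset\cX_L$ has fiber $Z_{m+M}$ at $0$, and fiber $Z_m\times Z_M^\eta$ at $\eta$. A class $w\in\HH^{i'}(Z^\eta_M)$ thus defines an operator
\[
\mu_w:\HH^i(Z_m)\to\HH^{i+i'}(Z_{m+M}),\qquad\mu_w(u)=(u\boxtimes w)\circ\spe .
\]
The function $f/(\pi^m\xi^M)$ on $\cZ_{m,M}$ can be reduced modulo $\pi$ or modulo $\xi$. The zero loci are $\cZ_{m+1,M}$ and $\cZ_{m,M+1}$. At $0$, both Gysin maps equal $e$. At $\eta$ they are $e\otimes1$ and $1\otimes e$, since a non-zero constant factor does not change a Kummer class. Therefore
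\begin{equation}\label{eq:comm}
\mu_w\,e=e\,\mu_w=\mu_{ew}.
\end{equation}

Now let $y$ be as in Lemma \ref{lem:class}, for the generic fibers of our charts. The closed subfamilies of $\cZ_{m,M}$ defined by $\fa\subset\pi^a\xi^{b_0}\B$ lift $\mu_y$ to maps
\[
\HH^*(Z_m\cap\{\ord\fa\ge a\})\to\HH^*(Z_{m+M}\cap\{\ord\fa\ge a+b_0\}).
\]
The differences of consecutive subfamilies give compatible maps
\begin{equation}\label{eq:graded}
\HH^*(Z_m\cap\{\ord\fa=a\})\to\HH^*(Z_{m+M}\cap\{\ord\fa=a+b_0\}).
\end{equation}
Both sides of \eqref{eq:graded} are direct sums of groups $\HH^*(T_\tau)$.

\begin{prop}\label{prop:iso}
The map \eqref{eq:graded} sends $\HH^i(T_\tau)$ into $\HH^{i+2k\nu_j}(T_{\tau+kv_j})$. There is $C_0$, depending only on the charts, such that this map is bijective whenever $\tau_j\ge C_0$.
\end{prop}

\begin{proof}
We may replace a family by an open subfamily with the same fiber at $0$, provided we restrict the classes at $\eta$ accordingly. So we may compute \eqref{eq:graded} on the open subfamily where $\fa$ generates exactly $\pi^a\xi^{b_0}\B$. Its points lift uniquely to $\cY(\B)$.

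Put $\rho=kv_j$. Let $\cT$ be the locus where each marked divisor $D$ pulls back to $\pi^{\tau_D}\xi^{\rho_D}\B$. It is closed in this subfamily, because it is defined by divisibility conditions on $D$ and on $A-D$. Its fibers are
\[
\cT_0=T_{\tau+\rho},\qquad\cT_\eta=T_\tau\times T^\eta_\rho .
\]
For $u\in\HH^i(T_\tau)$, the functional $u\boxtimes y$ factors through restriction to $\cT_\eta$, by Lemma \ref{lem:class}(1). This proves the first assertion. It remains to show that
\[
(1\otimes y)\circ\spe:H_c^*(T_{\tau+\rho})\to H^*_c(T_\tau)
\]
is bijective.

Choose $k_0\geq1$ such that $\pi^{k_0-1}\in\fb$ for all our charts. By Lemma \ref{lem:neron}, the scheme $\cY(V/\pi^{k_0})$ has a finite stratification with the following property: for each stratum $P$ there is a chart $\cN$ to which all arcs over $P$ lift, and $\ord\fb$ is constant on $P$. Reduction modulo $\pi^{k_0}$ induces a stratification of $\cT$. By the five lemma, it suffices to treat the part $\cT^P$ lying over one stratum.

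Take $C_0=k_0+\max_{\cN,j}(\tau_\cN)_j$, and assume $\tau_j\ge C_0$. If $\tau$ is not of the form \eqref{eq:type} for $\cN$, then neither is $\tau+\rho$, and both groups vanish. Otherwise $\tau=\tau_\cN+\sum a_hv_h$ with $a_j\ge k_0$. Let $b$ have entry $k$ at $j$ and $0$ elsewhere.

On $\cT^P$ the ideal $\fb$ pulls back to a fixed power of $\pi$. Indeed, after dividing by that power, it is the unit ideal modulo $\pi$ and it contains a power of $\pi$. So the points of $\cT^P$ lift to the blow-up of $\fb$, and modulo $\pi$ they lie in $\cN$. Let $\cT'\subset\cT^P$ be the open subfamily where they also lie in $\cN$ modulo $\xi$. It has the same fiber at $0$, and it is the image under $h$ of the part $\cW$ of $\cN_{a,b}(\B/\delta^L)$ lying over $P$. By Lemma \ref{lem:cov}, we may replace $\cT'$ by $\cW$.

Since $a_j\ge k_0$, the equation $g_j=\pi^{a_j}\xi^ku_j$ becomes $g_j=0$ modulo $\pi^{k_0}$. So $\cN_{a,b}$ and $\cN_{a,0}$ agree modulo $\pi^{k_0}$. Let $P'$ be the preimage of $P$ in $\cN_{a,0}(V/\pi^{k_0})$. We obtain a map to a constant family,
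\[
\cW\to P'\times S.
\]
The \'etale coordinates induce an \'etale map $\cN_{a,b}(\B/\delta^L)\to(\B/\delta^L)^n$. In case (I) this is a standard property of Weil restriction \cite[\S7.6]{BLR90}, and in case (II) it is \cite[Lemma VI.1.13]{FS}. Hence $\cW\to P'\times S$ is an \'etale map followed by an affine tower. It has a trace
\[
\mathrm{Tr}:R\Gamma_c(\cW/S)\to R\Gamma_c(P')_S[-2n(2L-k_0)],
\]
whose target is constant. Therefore $\mathrm{Tr}_\eta\circ\spe=\mathrm{Tr}_0$.

At $0$ our map is a truncation of jets of a smooth scheme, so $\mathrm{Tr}_0$ is bijective. At $\eta$ it is the product of such a truncation with the structure map of $\cN_{0,b}(B_\eta/\xi^L)$, after rescaling the $u_h$ by units. By Lemma \ref{lem:class}(1), $\mathrm{Tr}_\eta$ is $1\otimes y$ followed by a bijection. Thus $(1\otimes y)\circ\spe$ is bijective.
\end{proof}

Applying the proposition with $k=1$ reduces any type to one of the finitely many types with all $\tau_j\le C_0$. Hence
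\begin{equation}\label{eq:bdd}
\dim\HH^*(T_\tau)\le C,\qquad\HH^i(T_\tau)=0\ \text{ unless }\ \Bigl|i-2\sum_j\nu_j\tau_j\Bigr|\le C .
\end{equation}

\subsection{Proof of Theorems \ref{thm:fg} and \ref{C}}

\begin{proof}[Proof of Theorem \ref{thm:fg}]
The cylinder $Z_m$ is defined at level $m$, so $\HH^i(Z_m)=0$ for $i>2nm$. By Lemma \ref{lem:deep} and \eqref{eq:bdd}, only $O(m^{|I|})$ types contribute to the remaining degrees. This gives the bound on the dimension.

For $m\ge1$, let $Q_m'\subset Q_m\subset\HH^*(Z_m)$ be one of the two pairs
\[
\mathrm{im}\,e\subset\HH^*(Z_m),\qquad0\subset\ker e .
\]
We must show that $Q_m'$ and $Q_m$ agree in degrees below $2\sigma m-C$. By \eqref{eq:ei} and \eqref{eq:comm}, the operators $\iota$ and $\mu_y$ preserve both $Q$ and $Q'$. Suppose that $j$ is negligible, and choose $k$ with $y_{j,k}\in\mathrm{im}\,e$. By Lemma \ref{lem:class}(2), $\mu_y=e\mu_w=\mu_we$ for some $w$. So this operator sends $Q$ into $Q'$.

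Let $\gr_aQ_m$ be the image in $\HH^*(Z_m\cap\{\ord\fa=a\})$ of the preimage of $Q_m$ in $\HH^*(Z_m\cap\{\ord\fa\ge a\})$. Order the types lexicographically. For $\tau_A=a$ and $\tau_f\ge m$, let $\gr_\tau Q_m\subset\HH^*(T_\tau)$ consist of the $\tau$-components of those elements of $\gr_aQ_m$ whose components of smaller type vanish. Let $\beta(\tau,m,i)$ be its dimension in degree $i$, and define $\beta'\le\beta$ in the same way from $Q'$. If $\beta=\beta'$ at $(\tau,m,i)$ for all $\tau$, then $Q_m=Q'_m$ in degree $i$. This follows from the long exact sequences and Lemma \ref{lem:deep}.

The lexicographic order is invariant under translation. So Proposition \ref{prop:iso} and the operator $\iota$ give the following rules.
\begin{enumerate}
\item If $\tau_h\ge C_0$, then $\beta'(\tau,m,i)\le\beta'(\tau+v_h,\,m+N_h,\,i+2\nu_h)$.
\item If $m\geq2$, then $\beta'(\tau,m,i)\le\beta'(\tau,m-1,i)$.
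\item If $j$ is negligible, $k$ is as above and $\tau_j\ge C_0$, then
\[
\beta(\tau,m,i)\le\beta'(\tau+kv_j,\,m+kN_j,\,i+2k\nu_j).
\]
\end{enumerate}

We claim that for negligible $j$, the coordinate $\tau_j$ is bounded on the set of triples where $\beta>\beta'$. If not, take a sequence of such triples with $\tau_j\to\infty$. By \eqref{eq:type} and \eqref{eq:bdd}, we can pass to a subsequence along which:
\begin{itemize}
\item $\tau-\sum_h\tau_hv_h$ and $i-2\sum_h\nu_h\tau_h$ are constant;
\item each $\tau_h$ is constant, or is increasing and at least $C_0$;
\item $\tau_j$ increases by at least $k$ at each step, and $\tau_f-m$ is non-decreasing.
\end{itemize}
We can then go from each term to the next by using rule (3) once, followed by rules (1) and (2). So $\beta$ at one term is at most $\beta'$ at the next term, which is less than $\beta$ there. Thus $\beta$ is unbounded, contradicting \eqref{eq:bdd}.

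Finally, suppose that $\beta>\beta'$ at $(\tau,m,i)$. The coordinates $\tau_j$ with $\nu_j<\sigma N_j$ are bounded, so
\[
i\ \ge\ 2\sum_j\nu_j\tau_j-C\ \ge\ 2\sigma\sum_jN_j\tau_j-C\ \ge\ 2\sigma\tau_f-C\ \ge\ 2\sigma m-C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
If $\nu_j<\sigma N_j$, then $2k\nu_j<c_f(kN_j)$ for large $k$. Hence $j$ is negligible. Apply Theorem \ref{thm:fg} in the arithmetic case.
\end{proof}

\section{Stability of complex jet schemes}\label{s:smith}

In this section $K=\C$, which is isomorphic to $\C_p$, and we use singular cohomology. Let $\sigma_\ell(f)\in(0,\infty]$ be the minimum of $\nu_j/N_j$ over the non-negligible $j$. By Theorem \ref{thm:fg},
\begin{equation}\label{eq:low}
c_f(m)\ge2\sigma m-O(1)\quad\text{for every finite }\sigma\le\sigma_\ell(f).
\end{equation}
If $j$ attains the minimum, then each $y_{j,k}$ is non-zero in the cokernel of $e$. So
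\begin{equation}\label{eq:up}
c_f(m)\le2\sigma_\ell(f)\,m\quad\text{whenever }N_j\mid m.
\end{equation}
It is essential below that \eqref{eq:up} has no error term.

\subsection{A Smith inequality}

Let $R_m=\C[t]/t^m$, and let $\mathrm{top}:R_m\to\C$ be the coefficient of $t^{m-1}$. For $g\in\C[t][x]$, put
\[
\Omega_m(g)=\{(x,\theta)\in R_m^n\times R_m^\times:\ \re\,\mathrm{top}(\theta g(x))\ge0\}.
\]

\begin{lem}\label{lem:FS}
The highest degree in which $H^*_c(\Omega_m(g))$ is non-zero is $2(n+1)m-c_g(m)$.
\end{lem}

\begin{proof}
Integration over $\theta$ gives the pullback under $g$ of the Fourier--Sato transform of $\Lambda_{R_m^\times}$. The transforms of $\Lambda_{R_m}$ and $\Lambda_{tR_m}$ are $\Lambda_{\{0\}}[-2m]$ and $\Lambda_{\C t^{m-1}}[2-2m]$. The transform is an equivalence \cite[\S3.7]{KS90}, so the restriction map goes to a non-zero element of $H^2_{\{0\}}(\C,\Lambda)=\Lambda$. This element is the Gysin class up to a unit. Hence $R\Gamma_c(\Omega_m(g))[2m]$ is the fiber of the Gysin map $R\Gamma_c(Z_m)\to R\Gamma_c(Z_{m-1})[2]$ at level $m$.
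\end{proof}

\begin{prop}\label{prop:smith}
Split the variables as $x=(x',x'')$, and write $f=\sum_{i=0}^df^{(i)}$, where $f^{(i)}$ is homogeneous of degree $i$ in $x'$. Let $\ell=bd+1$ be prime, and put $g=\sum_it^{b(d-i)}f^{(i)}$. Then $c_g(\ell m)\le\ell\,c_f(m)$.
\end{prop}

\begin{proof}
We may assume that $c_f(m)$ is finite. Let $\Omega=\Omega_m(f)$, formed with the ring $R=\C[u]/u^m$, and let $h$ be the top degree of $H_c^*(\Omega)$. For real $a\ge0$, put
\[
R^a=R[t]/(t^\ell-a-u),
\]
and let $\mathrm{top}_a$ be the coefficient of $t^{\ell-1}u^{m-1}$. Define
\[
\Omega^a=\{(x,\theta)\in(R^a)^n\times(R^a)^\times:\ \re\,\mathrm{top}_a(\theta g(x))\ge0\}.
\]
Then $\Omega^0=\Omega_{\ell m}(g)$. Let $\widetilde\Omega$ be the union of the $\Omega^a$ over $a\in[0,\epsilon]$. This set is semi-algebraic, so $R\Gamma_c(\widetilde\Omega)\simeq R\Gamma_c(\Omega^0)$ for small $\epsilon$.

The group $G=\mu_\ell$ acts on $R^a$ by $[\zeta]:t\mapsto\zeta t$. We let it act on the variables by
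\[
(x',x'',\theta)\mapsto(\zeta^{-b}[\zeta]x',\ [\zeta]x'',\ [\zeta]\theta).
\]
This sends $\theta g(x)$ to $\zeta^{-bd}[\zeta](\theta g(x))$. Since $bd=\ell-1$, the function $\mathrm{top}_a(\theta g(x))$ is invariant. The fixed points are given by $x'=t^by'$, with $y'$, $x''$ and $\theta$ defined over $R$. On them $g(x)=t^{\ell-1}f(y',x'')$. Hence $\widetilde\Omega^G=\Omega\times[0,\epsilon]$.

For $a=\epsilon$, the element $a+u$ is an $\ell$-th power in $R^\times$, so $R^\epsilon$ is a product of $\ell$ copies of $R$. In the coordinates $y=(t^{-b}x',x'')$, the group $G$ permutes the factors cyclically, and
\[
\mathrm{top}_\epsilon(\theta g(x))=\frac1\ell\sum_{i=1}^\ell\mathrm{top}\bigl(\theta_if(y_i)\bigr).
\]
So $\Omega^\epsilon$ contains the product $\Omega^{\times\ell}$ as a closed $G$-subset, whose fixed locus is $\Omega\times\{\epsilon\}$. By the localization theorem of Smith theory \cite[VII.10]{Bro82}, the restriction
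\[
R\Gamma_c(\widetilde\Omega)\to R\Gamma_c(\Omega^{\times\ell})\simeq R\Gamma_c(\Omega)^{\otimes\ell}
\]
is an isomorphism on the Tate cohomology of $G$.

The complex $\Lambda[-h]$ is a retract of $R\Gamma_c(\Omega)$. Therefore $\Lambda[-\ell h]$, with trivial action, is a $G$-equivariant retract of $R\Gamma_c(\Omega)^{\otimes\ell}$. The composite $R\Gamma_c(\widetilde\Omega)\to\Lambda[-\ell h]$ is then onto in Tate cohomology, so it is non-zero in the derived category of $\Lambda[G]$. This is impossible if $R\Gamma_c(\widetilde\Omega)$ lies in degrees less than $\ell h$. So $H^*_c(\Omega^0)$ has top degree at least $\ell h$, and Lemma \ref{lem:FS} gives the claim.
\end{proof}

\begin{cor}\label{cor:hom}
If $f$ is homogeneous and $\ell\equiv1\bmod d$, then $c_f(m)\ge2\sigma_\ell(f)\,m$ for all $m\geq1$.
\end{cor}

\begin{proof}
Take $x'=x$, so that $g=f$. Then $c_f(m)\ge\ell^{-j}c_f(\ell^jm)$ for all $j$. Let $j\to\infty$ and use \eqref{eq:low}.
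\end{proof}

\subsection{Proof of Theorem \ref{D}}

Put $r=n-s$. By Bertini's theorem, we can choose coordinates, with $x'=(x_1,\dots,x_r)$, such that $f^{(d)}(x')$ has no critical point other than $0$. Let $b$ and $g$ be as in Proposition \ref{prop:smith}. We compute $c_g(\ell m)$ by stratifying the arcs according to $\ord x'$.

Suppose that $\ord x'=j<b$, and write $x'=t^jy'$ with $y'(0)\ne0$. Then $g=t^{dj}g_1$, where $g_1\equiv f^{(d)}(y')\bmod t$. Put $m'=\ell m-dj$, so that $m'\ge2$. The coefficient of $t^{m'-1}$ in $g_1$ is a non-constant affine function of the coefficient of $t^{m'-1}$ in $y'$. The lower coefficients of $g_1$ do not involve that variable. So $e$ is bijective on this stratum.

On the closed stratum $\ord x'\ge b$, which has codimension $rb$, we have $g(t^by',x'')=t^{\ell-1}f(y',x'')$. Together with Proposition \ref{prop:smith}, this gives
\[
\ell\,c_f(m)\ \ge\ c_g(\ell m)\ =\ 2rb+c_f\bigl(\ell(m-1)+1\bigr).
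\]
Put $\gamma(m)=c_f(m)-2mr/d$. Since $b=(\ell-1)/d$, the inequality reads
\[
\gamma(m)\ge\ell^{-1}\gamma\bigl(\ell(m-1)+1\bigr).
\]
Iterating it and using \eqref{eq:low}, we get
\begin{equation}\label{eq:gamma}
\gamma(m)\ge2(\sigma-r/d)(m-1)\quad\text{for every finite }\sigma\le\sigma_\ell(f).
\end{equation}
If $\sigma=\sigma_\ell(f)$ is finite, take $m$ as in \eqref{eq:up}. Then $(\sigma-r/d)m\ge(\sigma-r/d)(m-1)$, so $\sigma\ge r/d$. In all cases we may therefore take $\sigma=r/d$ in \eqref{eq:gamma}. This gives $\gamma(m)\ge0$.\qed

\section{Proof of the main analytic results}\label{s:an}

\subsection{From stability to point counts}

For $f\in\OF[x]$, write $E_f$ for $E_{f,\Phi}$ when $\Phi$ is the indicator function of $\OF^n$. Orthogonality of characters gives
\[
A_{f,F}(m):=\int_{\OF^\times}E_f(u\pi^{-m})\,du=\vol\{\ord f\ge m\}-q^{-1}\vol\{\ord f\ge m-1\}.
\]

\begin{prop}\label{prop:count}
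Suppose that $c_f(m)\ge2\sigma m$ for all $m\ge1$.
\begin{enumerate}
\item If $f\in\OF[x]$ and $\ell\ne p$, then $|A_{f,F}(m)|\le Cm^Cq^{-\sigma m}$.
\item If $f\in\Z[x]$, then this holds for $F=\Q_p$ and all large $p$, with $C$ independent of $p$.
\end{enumerate}
\end{prop}

\begin{proof}
At level $m$, let $\mathcal K_m$ be the fiber of the Gysin map
\[
R\Gamma_c(Z_m,\Z_\ell)\to R\Gamma_c(Z_{m-1},\Z_\ell)(1)[2],
\]
twisted by $(nm)$ and shifted by $[2nm]$. This is a perfect complex whose reduction modulo $\ell$ lies in degrees at most $-c(m)$. So the same holds for $\mathcal K_m\otimes\Q_\ell$, and its Betti numbers are at most those of the reduction. By Deligne's theorem \cite{Del80}, its cohomology in degree $-i$ has weights at most $-i$.

(1) In the arithmetic case, the trace of Frobenius on $\mathcal K_m$ is $A_{f,F}(m)$. The claim follows from Theorem \ref{C} and the dimension bound in Theorem \ref{thm:fg}.

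(2) We use jet schemes and a resolution defined over $\Q$. Work in the Grothendieck ring of $\ell$-adic representations of $\mathrm{Gal}(\overline\Q/\Q)$. Write $[W]$ for the class of $R\Gamma_c(W)$, put $\LL=[\A^1]$, and let $V_m$ be the class of $\mathcal K_m$. Then $V_m$ has weights at most $-2\sigma m$.

For $J\subset I$, let $E_J^\circ$ be the set of points of $Y$ lying on exactly the $E_j$ with $j\in J$. By \cite{DL98},
\begin{equation}\label{eq:DL}
\begin{gathered}
1+\sum_{m\ge1}V_mT^m=(1-\LL^{-1}T)\,\frac{1-T\zeta(T)}{1-T},\\
\zeta(T)=\LL^{-n}\sum_{J\subset I}[E_J^\circ]\prod_{j\in J}\frac{(\LL-1)\LL^{-\nu_j}T^{N_j}}{1-\LL^{-\nu_j}T^{N_j}} .
\end{gathered}
\end{equation}
By Denef's formula \cite[Theorem 3.1]{Den87}, the numbers $A_{f,\Q_p}(m)$ satisfy the same identity, with point counts over $\mathbb F_p$ in place of classes, for all large $p$. So $A_{f,\Q_p}(m)$ is the trace of Frobenius at $p$ on $V_m$, for all $p$ outside a finite set independent of $m$.

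By \eqref{eq:DL}, $V_m$ is a signed sum of at most $Cm^C$ Tate twists of representations from a fixed finite list. We may take these to be irreducible, and each of them is pure at all large $p$. The terms of weight greater than $-2\sigma m$ cancel. Bounding the remaining terms one by one gives the claim.
\end{proof}

For $k\ge1$, consider the convolution power
\[
f_k(x_1,y_1,\dots,x_k,y_k)=\sum_{i=1}^k\bigl(f(x_i)-f(y_i)\bigr).
\]

\begin{prop}\label{prop:red}
Let $\sigma>0$. Suppose that for every $k$ there are infinitely many $\ell$ such that $c_{f_k}(m)\ge4k\sigma m$ for all $m\geq1$. Then the conclusions of Theorem \ref{A} and Corollary \ref{cor}(2) hold for $f$ with $\sigma$ in place of $(n-s)/d$.
\end{prop}

\begin{proof}
Let $f\in\OF[x]$. We have $E_{f_k}=|E_f|^{2k}\ge0$, and $E_f(u\pi^{-m})$ depends only on $u\bmod\pi^m$. By Proposition \ref{prop:count}, for every unit $u$,
\[
q^{-m}|E_f(u\pi^{-m})|^{2k}\le A_{f_k,F}(m)\le Cm^Cq^{-2k\sigma m}.
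\]
Taking $k>1/(2\epsilon)$ gives
\begin{equation}\label{eq:eps}
|E_f(u\pi^{-m})|\le Cm^Cq^{-(\sigma-\epsilon)m}.
\end{equation}

If $f\in\Z[x]$, one constant works in \eqref{eq:eps} for all fields $\Q_p$. Indeed, Proposition \ref{prop:count}(2) handles large $p$, and part (1) handles the finitely many others. The sums $S_f$ factor by the Chinese remainder theorem, and $\prod_{p^m\|N}Cm^C=O(N^\epsilon)$. This proves the global estimate.

Any $\Phi$ is a linear combination of indicator functions of balls. Affine changes of variables and scaling preserve our hypothesis. So \eqref{eq:eps} gives $E_{f,\Phi}(\lambda)=O(|\lambda|^{-\sigma+\epsilon})$ for all $\Phi$ and all $\epsilon>0$.

To remove $\epsilon$, split $\Phi$ and subtract constants from $f$, so that $0$ is the only possible critical value on the support of $\Phi$. We use Igusa's expansion (\cite{Igu78}, \cite[Corollary 1.4.5]{Den91}). For large $|\lambda|$, it expresses $E_{f,\Phi}(\lambda)$ as a finite linear combination of the functions
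\[
\chi(\mathrm{ac}\,\lambda)\,|\lambda|^{z}(\log|\lambda|)^{j},\qquad 0\le j\le n-1.
\]
The exponents $z$ that occur are exactly the poles of the zeta functions of $(f,\Phi)$, where the one with trivial character is multiplied by $q^{z+1}-1$. Our bound forces $\re z\le-\sigma$ for all of them. This gives both the local estimate and the statement about poles.
\end{proof}

\subsection{Proof of Theorems \ref{A} and \ref{B}}

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{cor}]
The leading form of $f_k$ has a critical locus of codimension $2k(n-s)$. By Theorem \ref{D}, Proposition \ref{prop:red} applies with $\sigma=(n-s)/d$. It remains to prove Corollary \ref{cor}(1). The function $E_{f,\Phi}^k$ is integrable, and by Fourier inversion the density $\varrho$ satisfies
\[
|\varrho(y)-\varrho(y')|\le2\int_{|\lambda|>|y-y'|^{-1}}|E_{f,\Phi}(\lambda)|^k\,d\lambda=O\bigl(|y-y'|^{k\sigma-1-\epsilon}\bigr)
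\]
as $|y-y'|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix $k$, and put $g=f_k$ and $\sigma'=2k\sigma$. Then $g$ is homogeneous, and $A_{g,\Q_p}(m)=O_p(p^{-\sigma'm})$ for almost all $p$.

Define $\sigma_0$ in the same way as $\sigma_\ell(g)$, using rational coefficients. The cycle classes and the map $e$ are defined integrally. So an index that is negligible over $\Q$ is negligible modulo all large $\ell$, and $\sigma_\ell(g)\ge\sigma_0$ for such $\ell$. By Corollary \ref{cor:hom},
\[
c_g(m)\ge2\sigma_0m\quad\text{for all }m\text{ and all large }\ell\equiv1\bmod d.
\]
By Proposition \ref{prop:red}, it suffices to show that $\sigma_0\ge\sigma'$. We may assume that $\sigma_0$ is finite, and we fix one such $\ell$.

Let $j$ attain $\sigma_0$, and let $m$ be a multiple of $N_j$. The complex $\mathcal K_m\otimes\Q_\ell$ for $g$ lies in degrees at most $-2\sigma_0m$. In that degree it has a constituent of weight $-2\sigma_0m$, detected by the cycle class $y_{j,m/N_j}$. All other degrees have smaller weights, so this constituent cannot cancel. Thus $V_m$ has a constituent of weight $-2\sigma_0m$.

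On the other hand, write \eqref{eq:DL} as $P(T)/(D_1(T)D_2(T))$, where $P$ is a polynomial and
\[
D_1=(1-T)\prod_{\nu_h<\sigma'N_h}(1-\LL^{-\nu_h}T^{N_h}),\qquad D_2=\prod_{\nu_h\ge\sigma'N_h}(1-\LL^{-\nu_h}T^{N_h}).
\]
For almost all $p$, taking traces of Frobenius gives a series that converges for $|T|<p^{\sigma'}$. So $D_1$ divides $P$ after taking these traces. The leading coefficient of $D_1$ is a unit, so we can divide $P$ by $D_1$ with remainder. The remainder has trace zero at almost all $p$, and hence vanishes by Chebotarev's theorem.

The series \eqref{eq:DL} therefore has denominator $D_2$, so $V_m$ has weights at most $-2\sigma'm+C$. Letting $m\to\infty$ through multiples of $N_j$ gives $\sigma_0\ge\sigma'$.
\end{proof}

\end{document}
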